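\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}[section]
\newcommand{\mv}[1]{\boldsymbol{#1}}
\newcommand{\Tr}{\mathtt{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\val}{\mathrm{val}}

\title{Exact Approximation Thresholds for Beamforming under Interference-Power Constraints and for Binary Quadratic Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A multi-antenna transmitter that shares its spectrum with $K$ primary receivers must keep the interference power at each of them below a limit. If it sends a single data stream to a multi-antenna receiver, it has to maximize a convex quadratic function over an intersection of ellipsoids. Semidefinite relaxation solves this problem within a factor $O(\log K)$. It also solves binary quadratic programming in $N$ variables within a factor $O(\log N)$. Whether these factors can be improved has been an open question, and the known lower bounds neither reach them nor follow from $\mathrm{P}\neq\mathrm{NP}$ alone.

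This paper determines both thresholds, including their leading constants. For beamforming, the threshold is $2\ln K$ for real channels and $\ln K$ for complex channels, and it is divided by $d$ when $d$ data streams are allowed. For binary quadratic programming, the threshold is $\ln N$. In each case a randomized polynomial-time algorithm attains $1+\epsilon$ times the threshold, while attaining $1-\epsilon$ times the threshold is NP-hard. The lower bounds encode a label cover instance entirely in the interference-power constraints. Their constant comes from a Lagrange dual decomposition that divides the budget $\ln K$ among independent sub-channels. It also follows that the width of a set of $K$ points is NP-hard to approximate within $(1-\epsilon)\sqrt{2\ln K}$.
\end{abstract}

\section{Introduction}

In a cognitive radio network, a secondary transmitter may use a licensed band provided that it does little harm to the primary receivers. Zhang and Liang \cite{ZL} modeled this requirement by one interference-power constraint for each of $K$ primary receivers. They showed that the design of the transmit covariance matrix is then a convex problem, and that beamforming is optimal when the secondary receiver has one antenna. They also developed precoders based on null-space projection, and they shared a power budget among parallel sub-channels by Lagrange dual decomposition. Their work does not consider a limit on the number of data streams. With such a limit and a multi-antenna receiver, convexity is lost. For one stream, the task becomes the maximization of a convex quadratic form over an intersection of concentric ellipsoids.

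This task has a long history outside communications. Nemirovski, Roos and Terlaky \cite{NRT} proved that semidefinite relaxation (SDR) approximates it within a factor $O(\log K)$, and within $2\ln(2K)$ for real constraints of rank one. Complex data were treated in \cite{LSTZ}, and solutions of higher rank in \cite{SYZ}. The same method approximates the width of $K$ points within $O(\sqrt{\log K})$ \cite{NRT,VVYZ}. The best known relative of the problem is binary quadratic programming (BQP), in which a quadratic form with zero diagonal is maximized over $\{-1,1\}^N$. BQP describes the ground-state energy of an Ising spin glass and arises in correlation clustering. SDR approximates it within $O(\log N)$ \cite{NRT,Meg,CW}, and the gap of the relaxation is $\Theta(\log N)$ \cite{AMMN}.

A gap for one relaxation does not exclude better algorithms, and finding the true threshold has been a recognized problem since \cite{ABHKS}; see the survey \cite{KN}. Assuming that NP has no quasi-polynomial-time algorithms, Arora {\it et al.} \cite{ABHKS} excluded a factor $(\log N)^{\gamma}$ for BQP, for some $\gamma>0$. Khot and Safra \cite{KS} raised the exponent to $1/6-o(1)$. Minzer and Zheng \cite{MZ} raised it to $1-o(1)$, again through a quasi-polynomial reduction. For a convex objective, which is the case in beamforming and in the width problem, Brieden \cite{Bri} excluded constant factors unless $\mathrm{P}=\mathrm{NP}$. Varadarajan {\it et al.} \cite{VVYZ} excluded $(\log K)^{\gamma}$ for a small $\gamma>0$ under the quasi-polynomial assumption. These are the strongest bounds known to us. They leave open both the order of the thresholds and what can be proved from $\mathrm{P}\ne\mathrm{NP}$.

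This paper answers these questions as follows.
\begin{itemize}
\item For beamforming with $K$ primary receivers, it is NP-hard to achieve the factor $(2-\epsilon)\ln K$ for real channels, or $(1-\epsilon)\ln K$ for complex channels. The reduction is deterministic and runs in polynomial time. SDR attains the same leading constants.
\item For any fixed number $d$ of data streams, both thresholds are divided by exactly $d$. We also obtain the smallest rate loss that an efficient single-stream design can guarantee, and a lower bound of the optimal order for the width problem.
\item For BQP, it is NP-hard to achieve the factor $(1-\epsilon)\ln N$. A new analysis of truncated Gaussian rounding achieves $(1+\epsilon)\ln N$, which halves the leading constant of \cite{NRT}.
\end{itemize}

The closest earlier work is the sequence \cite{ABHKS,KS,MZ}. There, the consistency of a labeling is rewarded by the objective function, and progress came from two-prover games with a better tradeoff between alphabet size and soundness. Here the objective is just the received power, and all the structure lies in interference-power constraints of the kind studied in \cite{ZL}. The alphabet may then be polynomially large, so the label cover theorem of Dinur and Steurer \cite{DS} suffices. It is the only deep result that we use. Two further tools, which have analogues in \cite{ZL}, enter the proofs. Dual decomposition over sub-channels yields the exact constant, and null-space projection carries the result over to BQP.

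Other ingredients also have earlier sources. Partitioning the alphabet of one vertex among its neighbors comes from the set cover reductions of Lund and Yannakakis \cite{LY} and Feige \cite{Feige}. The contrast between one bounded term and a nearly Gaussian sum underlies \cite{ABHKS,KO,GRSW}. Pairwise independent sampling follows \cite{CG}, and truncated Gaussian rounding follows \cite{CW}. Removing a diagonal by duplicating variables is a standard device; see, e.g., \cite{ABHKS}.

Section \ref{sec:model} states the problems. Section \ref{sec:single} proves the lower bound for one data stream. Section \ref{sec:multi} extends it to several streams and gives the matching algorithm. Section \ref{sec:bqp} treats BQP, and Section \ref{sec:conclusion} lists what remains open. The proofs of the lemmas are in the appendices.

Throughout, $\mathbb{F}$ is $\mathbb{R}$ or $\mathbb{C}$, with $\kappa=1$ for $\mathbb{R}$ and $\kappa=2$ for $\mathbb{C}$. The conjugate transpose is denoted by $\dag$, the Euclidean norm by $\|\cdot\|$, and the largest modulus of a coordinate by $\|\cdot\|_\infty$. We write $[m]=\{1,\ldots,m\}$ and $\mathbb{Z}_q=\{0,\ldots,q-1\}$. The indicator of an event $\mathcal{A}$ is $1(\mathcal{A})$. A standard Gaussian variable over $\mathbb{F}$ has zero mean and unit variance, and is circularly symmetric if $\mathbb{F}=\mathbb{C}$.

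\section{System Model and Problem Formulation}\label{sec:model}

Let $\mv{H}$ be the channel from the secondary transmitter to its own receiver, and let $\mv{G}_k$ be the channel to the $k$-th primary receiver. The transmit power is limited to $P_t>0$, and the interference power at the $k$-th primary receiver to $\Gamma_k>0$. With at most $d$ data streams, the transmit covariance matrix $\mv{S}$ that maximizes the received power solves ({\bf P1})
\begin{eqnarray*}
\mathtt{Maximize} && \Tr(\mv{H}\mv{S}\mv{H}^{\dag})\\
\mathtt{Subject\ to} && \Tr(\mv{S})\le P_t,\\
&& \Tr(\mv{G}_k\mv{S}\mv{G}_k^{\dag})\le\Gamma_k,\quad k\in[K],\\
&& \mv{S}\succeq0,\quad \mathtt{Rank}(\mv{S})\le d .
\end{eqnarray*}
For $d=1$ and unit noise power, the objective is the signal-to-noise ratio (SNR) after maximal-ratio combining. For general $d$, it determines the rate at low SNR.

Our lower bounds already hold for single-antenna primary receivers and an inactive transmit-power constraint. For $d=1$ and $\mv{S}=\mv{v}\mv{v}^{\dag}$, this case is ({\bf P2})
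\begin{eqnarray*}
\mathtt{Maximize} && \|\mv{H}\mv{v}\|^2\\
\mathtt{Subject\ to} && |\mv{g}_k\mv{v}|\le1,\quad k\in[K],
\end{eqnarray*}
where the $\mv{g}_k$ are row vectors. Finally, for a real symmetric $N\times N$ matrix $\mv{A}$ with zero diagonal, BQP is ({\bf P3})
\begin{eqnarray*}
\mathtt{Maximize} && \mv{x}^T\mv{A}\mv{x}\\
\mathtt{Subject\ to} && \mv{x}\in\{-1,1\}^N .
\end{eqnarray*}
Its optimal value is nonnegative, because the objective has mean zero over the cube.

All data have rational real and imaginary parts, and all dimensions are part of the input. An algorithm {\it achieves the factor} $\rho$ if, for all sufficiently large $K$ (or $N$), it returns a feasible point whose value is at least the optimum divided by $\rho$. A randomized algorithm must do so with probability at least $2/3$. NP-hardness excludes deterministic polynomial-time algorithms unless $\mathrm{P}=\mathrm{NP}$, and randomized ones unless $\mathrm{NP}\subseteq\mathrm{BPP}$. As usual, we treat semidefinite programs as solved exactly and Gaussian variables as sampled exactly. Finite precision affects only the $\epsilon$ in our statements.

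The reduction starts from {\it label cover}. An instance consists of:
\begin{itemize}
\item a bipartite multigraph with left vertices $\mathcal{U}$, right vertices $\mathcal{W}$, edges $\cE$, and no isolated vertices;
\item alphabets $\Sigma$ and $\Delta$, and a map $\pi_e:\Sigma\to\Delta$ for every edge $e$.
\end{itemize}
A labeling $\ell$ assigns elements of $\Sigma$ to $\mathcal{U}$ and elements of $\Delta$ to $\mathcal{W}$. It satisfies an edge $e$ with ends $u$ and $w$ if $\pi_e(\ell(u))=\ell(w)$. The largest fraction of edges satisfied by a labeling is denoted by $\val$. The size of the instance is $n=\max(|\cE|,|\Sigma|,|\Delta|)$. We write $u(e)$ for the left end of $e$, and $\cE_w$ for the set of edges at $w$. The following theorem of Dinur and Steurer builds on \cite{MR}.

\begin{fact}[\cite{DS}]\label{fact:lc}
For every constant $\alpha>0$, it is NP-hard to distinguish label cover instances with $\val=1$ from those with $\val\le(\ln n)^{-\alpha}$.\footnote{Allowing partial maps $\pi_e$ makes no difference. Replace each edge by $n$ copies, and let each copy send the labels outside its domain to a new symbol used by that copy alone. This raises the value by at most $1/n$. Polynomial changes of $n$ are absorbed by increasing $\alpha$.}
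\end{fact}

\section{One Data Stream}\label{sec:single}

Fix $\eta\le1/100$ such that $1/\eta$ is a positive integer. We take a label cover instance whose size $n$ exceeds a constant depending on $\eta$. Smaller instances can be solved by exhaustive search. Set
\[
M=8/\eta^3,\qquad D=(16n^3)^M,
\]
choose a prime $q$ with $3D/\eta\le q\le6D/\eta$, and set
\begin{equation}\label{eq:par}
J=\lceil\ln q\rceil,\qquad L=J/\eta^2,\qquad B=JM=8L/\eta .
\end{equation}
Thus $q$ and $e^L$ are polynomial in $n$, and $L=\Theta(\ln n)$. Since $\eta\le1/100$, we have
\begin{equation}\label{eq:slack}
J\bigl(5+\ln(3/\eta)\bigr)\le\eta L .
\end{equation}

\subsection{Construction of the Channels}

\subsubsection{Secondary link}
There is one transmit antenna for each pair $(u,i)\in\mathcal{U}\times\Sigma$. We write $\mv{v}_u=(v_{u,i})_{i\in\Sigma}$. For each $e\in\cE$ and $i\in\Sigma$, there are $|\cE|$ receive antennas that observe $v_{u(e),i}/|\cE|$. Hence
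\begin{equation}\label{eq:f}
f(\mv{v})\triangleq\|\mv{H}\mv{v}\|^2=\frac{1}{|\cE|}\sum_{e\in\cE}\|\mv{v}_{u(e)}\|^2 .
\end{equation}

\subsubsection{Probes}
Let $\mathcal{Z}=\{\pm1\}$ if $\mathbb{F}=\mathbb{R}$, and $\mathcal{Z}=\{\pm1,\pm\sqrt{-1}\}$ if $\mathbb{F}=\mathbb{C}$. Encode each $i\in\Sigma$ by bits $i_1,\ldots,i_\lambda$, where $\lambda=\lceil\log_2n\rceil$. Let $\Xi$ be the family of maps
\[
\xi(i)=\zeta_0\zeta_1^{i_1}\cdots\zeta_\lambda^{i_\lambda},
\]
indexed by $(\zeta_0,\ldots,\zeta_\lambda)\in\mathcal{Z}^{\lambda+1}$. It has at most $16n^2$ members. For a uniformly chosen member, $\E[\xi(i)\overline{\xi(i')}]=1(i=i')$. Moreover, the law of $\xi$ is invariant under multiplication by any element of $\mathcal{Z}$.

A {\it probe} at $w\in\mathcal{W}$ is an element $\omega=(e,\xi)$ of $\Omega_w=\cE_w\times\Xi$. Note that $|\Omega_w|^M\le D$. For $S\subseteq\Delta$, define the linear form
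\begin{equation}\label{eq:F}
F_{S,\omega}(\mv{v})=\sum_{i:\ \pi_e(i)\in S}\xi(i)\,v_{u(e),i}.
\end{equation}

\subsubsection{Sub-channels}
Identify $\Delta$ with a subset of $[n]$, and $\mathbb{Z}_B$ with $[J]\times[M]$. A seed $b=(b_0,b_1)\in\mathbb{Z}_q^2$ partitions $\Delta$ into $B$ {\it cells} $S_{j,m}$, by sending $a\in\Delta$ to the cell numbered
\[
\bigl((b_0+b_1a)\bmod q\bigr)\bmod B .
\]
The cells $S_{j,1},\ldots,S_{j,M}$ form the $j$-th {\it sub-channel}. For $z=(\omega_1,\ldots,\omega_M)\in\Omega_w^M$, its output is
\begin{equation}\label{eq:X}
X_{j,z}(\mv{v})=\sum_{m=1}^MF_{S_{j,m},\omega_m}(\mv{v}).
\end{equation}
Number the elements of $\Omega_w^M$ starting from zero. A second seed $c=(c_0,c_1)\in\mathbb{Z}_q^2$ defines a list $z_1,\ldots,z_q$, in which $z_t$ is the element numbered
\[
\bigl((c_0+c_1t)\bmod q\bigr)\bmod|\Omega_w|^M .
\]

\subsubsection{Primary receivers}
The linear forms $\mv{g}_k\mv{v}$ are the following, counted with repetition.
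\begin{itemize}
\item Type I: $F_{\Delta,\omega}(\mv{v})$, for every $w\in\mathcal{W}$ and $\omega\in\Omega_w$.
\item Type II: $\sum_{j\in\mathcal{J}}X_{j,z_{t_j}}(\mv{v})$, for every $w\in\mathcal{W}$, all seeds $b$ and $c$, every nonempty $\mathcal{J}\subseteq[J]$, and all indices $t_j\in[q]$ such that
\begin{equation}\label{eq:budget}
\sum_{j\in\mathcal{J}}\ln t_j\le L .
\end{equation}
\end{itemize}

A Type II receiver chooses one list entry in each sub-channel that it uses, and entries far down the list cost more. The budget (\ref{eq:budget}) keeps the number of receivers near $e^L$. If $\mv{v}$ encodes a labeling that satisfies every edge, then only the cell containing the label of $w$ can contribute, whichever entries are chosen. This gives the first lemma.

\begin{lemma}\label{lem:size}
The instance of {\bf P2} above can be constructed in time polynomial in $n$, and has the following properties.
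\begin{itemize}
\item[(a)] $K\ge n$ and $\ln K\le(1+2\eta)L$.
\item[(b)] Every feasible $\mv{v}$ satisfies $\|\mv{v}_u\|\le1$ for all $u$. In particular, $f(\mv{v})\le1$.
\item[(c)] If $\val=1$, there is a $\mv{v}$ with $f(\mv{v})=1$ and $\mv{g}_k\mv{v}\in\mathcal{Z}\cup\{0\}$ for all $k$.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:size}.
\end{IEEEproof}

\subsection{Distribution of the Power over the Sub-Channels}

Now fix any feasible $\mv{v}$. The power that a right vertex $w$ sees on the label $a\in\Delta$, and the total power that it sees, are
\[
p_w(a)=\frac{1}{|\cE_w|}\sum_{e\in\cE_w}\ \sum_{i:\ \pi_e(i)=a}|v_{u(e),i}|^2,\qquad p_w=\sum_{a\in\Delta}p_w(a).
\]
By (\ref{eq:f}) and Lemma \ref{lem:size}(b),
\begin{equation}\label{eq:avg}
f(\mv{v})=\sum_w\frac{|\cE_w|}{|\cE|}\,p_w,\qquad p_w\le1 .
\end{equation}
When $\val$ is small, a typical vertex sees little power on every single label.

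\begin{lemma}\label{lem:spread}
$\displaystyle\sum_w\frac{|\cE_w|}{|\cE|}\max_ap_w(a)\le\val$.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:spread}.
\end{IEEEproof}

For given $w$ and $b$, let $Y_j(z)=\mathrm{Re}\,X_{j,z}(\mv{v})$. We regard $Y_j$ as a random variable, with $z$ uniform on $\Omega_w^M$. It is a sum of $M$ independent symmetric terms. If the power is spread out, then the moment generating function of $Y_j$ is almost as large as that of a Gaussian variable.

\begin{lemma}\label{lem:mgf}
Suppose that $\max_ap_w(a)\le L^{-4}$ and $p_w\ge\kappa(1+13\eta)/(2L)$. Then there is a seed $b$ such that
\begin{equation}\label{eq:mgf}
\sum_{j=1}^J\ln\E\,e^{sY_j}\ge(1-\eta)(1+10\eta)\frac{s^2}{4L}\qquad\text{for all }0\le s\le4L .
\end{equation}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:mgf}.
\end{IEEEproof}

\subsection{Dual Decomposition}

We next look for a primary receiver that collects as much interference as the budget (\ref{eq:budget}) allows. An {\it option} for sub-channel $j$ is a pair $(y,\gamma)$ of a gain and a cost. The options are $(0,0)$ and the pairs
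\[
\left(y,\ \ln\frac{1}{\Pr(Y_j\ge y)}\right),
\]
where $y$ ranges over the positive values taken by $Y_j$. There are finitely many options, and each cost lies in $[0,\ln D]\subseteq[0,J]$. An {\it allocation} selects one option $(y_j,\gamma_j)$ for each $j$. Consider the problem ({\bf P4})
\begin{eqnarray*}
\mathtt{Maximize} && \sum_{j=1}^Jy_j\\
\mathtt{Subject\ to} && \sum_{j=1}^J\gamma_j\le(1-\eta)L .
\end{eqnarray*}
Every feasible allocation is nearly realized by some Type II receiver, which bounds its gain.

\begin{lemma}\label{lem:budget}
For all $w$ and $b$, the optimal value of {\bf P4} is at most $1/(1-\eta)$.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:budget}.
\end{IEEEproof}

The sub-channels in {\bf P4} are coupled only through one budget, as in the multi-channel problem of \cite[Sec.~V]{ZL}. Introducing a common price $\theta\ge0$ for the gain separates the problem into the $J$ subproblems
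\begin{equation}\label{eq:phi}
\phi_j(\theta)=\max_{(y,\gamma)}\ (\theta y-\gamma),
\end{equation}
where the maximum is over the options of sub-channel $j$. Although {\bf P4} is not convex, its duality gap is small, because no single option uses much of the budget. Also, $\phi_j$ is bounded below in terms of the moment generating function of $Y_j$. These two facts make (\ref{eq:mgf}) incompatible with Lemma \ref{lem:budget}, and lead to the next lemma.

\begin{lemma}\label{lem:dual}
If $\max_ap_w(a)\le L^{-4}$, then $p_w<\kappa(1+13\eta)/(2L)$.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:dual}.
\end{IEEEproof}

Together, the lemmas give the main lower bound.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ and either field, it is NP-hard to distinguish instances of {\bf P2} with optimal value $1$ from those with optimal value at most
\[
\frac{(1+\epsilon)\kappa}{2\ln K}.
\]
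This remains true when $K$ is required to exceed any given constant.
\end{theorem}
\begin{IEEEproof}
Choose $\eta$ with $17\eta\le\epsilon$, and apply the construction to Fact \ref{fact:lc} with $\alpha=7$. If $\val=1$, the optimal value is $1$ by Lemma \ref{lem:size}.

Suppose instead that $\val\le(\ln n)^{-7}$. For large $n$, this implies $\val\le L^{-6}$. Let $\mv{v}$ be feasible. By Lemma \ref{lem:spread} and Markov's inequality, the vertices with $\max_ap_w(a)>L^{-4}$ have total weight at most $L^{-2}$ in (\ref{eq:avg}). Lemma \ref{lem:dual} applies to all other vertices. Hence, for large $n$,
\[
f(\mv{v})\le\frac{\kappa(1+13\eta)}{2L}+\frac{1}{L^2}\le\frac{\kappa(1+14\eta)}{2L}\le\frac{\kappa(1+17\eta)}{2\ln K},
\]
where the last step uses Lemma \ref{lem:size}(a). The final assertion follows from $K\ge n$.
\end{IEEEproof}

\begin{remark}
The number of secondary receive antennas grows with $n$ in this construction. Some such growth is to be expected: with one receive antenna, {\bf P2} is a second-order cone program for every $K$ \cite{ZL}.
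\end{remark}

\section{Multiple Data Streams}\label{sec:multi}

\subsection{Semidefinite Relaxation}

Fix $d\ge1$. The standard randomization procedure for {\bf P1} is the following algorithm ({\bf A1}).
\begin{itemize}
\item {\bf Solve} {\bf P1} without the rank constraint, obtaining $\mv{S}^\star$.
\item {\bf Repeat} a constant number of times, depending on $\epsilon$:
\begin{itemize}
\item[1.] Draw independent standard Gaussian vectors $\mv{n}_1,\ldots,\mv{n}_d$ over $\mathbb{F}$.
\item[2.] Set $\mv{v}_l=(\mv{S}^\star)^{1/2}\mv{n}_l$ and $\mv{S}=\sum_{l=1}^d\mv{v}_l\mv{v}_l^{\dag}$.
\item[3.] Multiply $\mv{S}$ by the largest scalar that makes it feasible.
\end{itemize}
\item {\bf Return} the best matrix found.
\end{itemize}
Its analysis is essentially that of \cite{NRT,LSTZ,SYZ}. We include it in order to record the leading constant.

\begin{lemma}\label{lem:sdr}
For every $\epsilon>0$, Algorithm {\bf A1} achieves the factor $(1+\epsilon)\,2\ln K/(\kappa d)$.
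\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:sdr}.
\end{IEEEproof}

\subsection{The Threshold and Its Consequences}

\begin{theorem}\label{thm:streams}
Fix $d\ge1$ and $0<\epsilon<1$, and let $\rho_K=2\ln K/(\kappa d)$. For {\bf P1}, the factor $(1+\epsilon)\rho_K$ is achievable in randomized polynomial time, and achieving the factor $(1-\epsilon)\rho_K$ is NP-hard.
\end{theorem}
\begin{IEEEproof}
The first assertion is Lemma \ref{lem:sdr}. For the second, take the instances of Theorem \ref{thm:main} with $\mv{G}_k=\mv{g}_k$, $\Gamma_k=1$ and $P_t=n$.

If $\val=1$, the vector of Lemma \ref{lem:size}(c) has $\|\mv{v}\|^2\le|\mathcal{U}|\le n$, so the optimum of {\bf P1} is at least $1$. In the other case, write a feasible matrix as $\mv{S}=\sum_{l=1}^d\mv{v}_l\mv{v}_l^{\dag}$. Each $\mv{v}_l$ is feasible for {\bf P2}, so the value of $\mv{S}$ is at most $(1+\epsilon)/\rho_K$. Since $1/(1-\epsilon)>1+\epsilon$, an algorithm with factor $(1-\epsilon)\rho_K$ separates the two cases.
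\end{IEEEproof}

For one stream, the theorem can be restated in terms of the rate $\log_2(1+\|\mv{H}\mv{v}\|^2)$.

\begin{corollary}
Let $\mathbb{F}=\mathbb{C}$, $d=1$ and $\epsilon>0$. For large $K$, Algorithm {\bf A1} comes within $\log_2\ln K+\epsilon$ bits of the best single-stream rate. Guaranteeing a loss of at most $\log_2\ln K-\epsilon$ bits is NP-hard.
\end{corollary}
\begin{IEEEproof}
For $\rho\ge1$ and $x>0$,
\[
\log_2\rho-\log_2(1+1/x)\le\log_2\frac{1+\rho x}{1+x}\le\log_2\rho .
\]
The right inequality and Lemma \ref{lem:sdr} give the first assertion. For the second, multiply $\mv{H}$ by $K$ in the instances of Theorem \ref{thm:main}, and use the left inequality.
\end{IEEEproof}

The {\it width} of a finite set in a Euclidean space is the smallest distance between two parallel hyperplanes that enclose it. The next bound has the same order as the algorithms of \cite{NRT,VVYZ}.

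\begin{corollary}
For every $\epsilon>0$, it is NP-hard to approximate the width of a set of $K$ points within the factor $(1-\epsilon)\sqrt{2\ln K}$.
\end{corollary}
\begin{IEEEproof}
Take the real instances of Theorem \ref{thm:main}. Substitute $\mv{x}_u=s_u\mv{v}_u$, where $s_u$ is rational and $s_u^2$ is within a factor $1\pm\eta$ of $\deg(u)/|\cE|$. Then $\|\mv{x}\|^2$ is within the same factor of $f(\mv{v})$, and the constraints take the form $|\mv{g}'_k\mv{x}|\le1$. The set of at most $2K$ points $\pm\mv{g}'_k$ has width
\[
2\min_{\|\mv{x}\|=1}\max_k|\mv{g}'_k\mv{x}|=2\Bigl(\max\bigl\{\|\mv{x}\|^2:\ |\mv{g}'_k\mv{x}|\le1\ \text{for all }k\bigr\}\Bigr)^{-1/2}.
\]
The assertion follows because $\ln(2K)=(1+o(1))\ln K$.
\end{IEEEproof}

\section{Binary Quadratic Programming}\label{sec:bqp}

\subsection{Reduction by Null-Space Projection}

Consider a real instance from Section \ref{sec:single}, and let $\mv{G}$ be the matrix with rows $\mv{g}_k$. By Lemma \ref{lem:size}(b), the feasible set is bounded, so $\mv{G}$ has full column rank. Put $\mv{G}^+=(\mv{G}^T\mv{G})^{-1}\mv{G}^T$, and let $\mv{\Pi}=\mv{I}-\mv{G}\mv{G}^+$ be the projection onto the null space of $\mv{G}^T$.

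We take the vector $\mv{y}\in[-1,1]^K$ of interference amplitudes as the new variable, and penalize the component of $\mv{y}$ that no beamformer can produce:
\begin{equation}\label{eq:Phi}
\Phi(\mv{y})=f(\mv{G}^+\mv{y})-(1+1/\eta)\|\mv{\Pi}\mv{y}\|^2 .
\end{equation}
Replacing each $y_k$ by an average of signs then makes the diagonal negligible.

\begin{lemma}\label{lem:cube}
From a real instance of Section \ref{sec:single} with optimal value $f^\star$, one can construct in polynomial time an instance of {\bf P3} with $N=2K^2\lceil\ln K\rceil^2$ variables and the following properties. Its optimal value is at most $(1+\eta)f^\star+o(1/\ln K)$. If $\val=1$, its optimal value is at least $1-o(1)$.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:cube}.
\end{IEEEproof}

\subsection{Rounding with a Lower Truncation Level}

Lemma \ref{lem:cube} roughly squares the size, and so turns the gap $2\ln K$ into $\ln N$. This loss is unavoidable, as the following algorithm ({\bf A2}) shows.
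\begin{itemize}
\item {\bf Solve} the relaxation $R^\star=\max\{\Tr(\mv{A}\mv{X}):\ \mv{X}\succeq0,\ X_{ii}\le1\}$, obtaining $\mv{X}^\star$. Set $T=\sqrt{(1+\eta)\ln N}$.
\item {\bf Repeat} $O(\eta^{-1}\ln N)$ times:
\begin{itemize}
\item[1.] Draw a centered Gaussian vector $\mv{h}$ with covariance $\mv{X}^\star$, and set $y_i=h_i\,1(|h_i|\le T)$.
\item[2.] Start from whichever of $\mv{y}/T$ and $\mv{0}$ has the larger objective value.
\item[3.] Move the coordinates one at a time to $\pm1$ without decreasing the objective.
\end{itemize}
\item {\bf Return} the best vector found.
\end{itemize}
Step 3 is possible because the objective is affine in each coordinate. The level $\sqrt{2\ln N}$ would make truncation rare altogether. At our lower level many coordinates may be truncated, but usually fewer than $\sqrt N$, and this turns out to be enough.

\begin{lemma}\label{lem:round}
For large $N$, with probability at least $2/3$, Algorithm {\bf A2} returns a vector of value at least $(1-2\eta)R^\star/T^2$.
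\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:round}.
\end{IEEEproof}

\begin{theorem}\label{thm:bqp}
Fix $0<\epsilon<1$. For {\bf P3}, the factor $(1+\epsilon)\ln N$ is achievable in randomized polynomial time, and achieving the factor $(1-\epsilon)\ln N$ is NP-hard.
\end{theorem}
\begin{IEEEproof}
The first assertion follows from Lemma \ref{lem:round} with small $\eta$, because $R^\star$ is at least the optimal value. For the second, apply Lemma \ref{lem:cube} to the real instances in the proof of Theorem \ref{thm:main}. Since $\ln N=(2+o(1))\ln K$, it is NP-hard to distinguish an optimal value of at least $1-o(1)$ from one of at most
\[
\frac{(1+\eta)(1+17\eta)+o(1)}{\ln N}.
\]
It remains to take $\eta$ small compared with $\epsilon$.
\end{IEEEproof}

\section{Concluding Remarks and Future Directions}\label{sec:conclusion}

Transmit design under $K$ interference-power constraints has the approximation threshold $2\ln K/(\kappa d)$ when it is limited to $d$ streams, and BQP has the threshold $\ln N$. In both problems, semidefinite relaxation with Gaussian rounding is optimal to first order among randomized polynomial-time algorithms, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

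Several questions are not answered here. We have not determined the lower-order terms of the thresholds, or the exact constant when $d$ grows with $K$. For $d>1$ our objective is the received power, and the threshold for the log-determinant rate at high SNR remains to be found. It would also be useful to know how the threshold depends on the number of secondary receive antennas, and whether the method gives tight bounds for BQP on restricted families of graphs.

\appendices

\section{Proof of Lemma \ref{lem:size}}\label{app:size}

(a) Let $Q$ be the number of choices of $\mathcal{J}$ and $(t_j)_{j\in\mathcal{J}}$ that satisfy (\ref{eq:budget}). Each such choice has $e^{(1+\eta)L}\prod_{j\in\mathcal{J}}t_j^{-1-\eta}\ge1$. Therefore
\[
Q\le e^{(1+\eta)L}\Bigl(1+\sum_{t\ge1}t^{-1-\eta}\Bigr)^J\le e^{(1+\eta)L}(3/\eta)^J .
\]
There are at most $16n^3\le q$ receivers of Type I, and exactly $|\mathcal{W}|q^4Q$ of Type II. Since $1\le|\mathcal{W}|\le n\le q/2$, we get $n\le K\le q^5Q$. As $\ln q\le J$, inequality (\ref{eq:slack}) gives $\ln K\le(1+2\eta)L$.

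In particular, $K$ is polynomial in $n$. The prime $q$ can be found by trial division, and the admissible choices can be listed by depth-first search. So the construction takes polynomial time.

(b) Given $u$, choose an edge $e$ with $u(e)=u$. Averaging the Type I constraints over $\xi$ gives
\[
\|\mv{v}_u\|^2=\E_\xi\,|F_{\Delta,(e,\xi)}(\mv{v})|^2\le1 .
\]

(c) Let $\ell$ satisfy all edges, and put $v_{u,i}=1(i=\ell(u))$. Then $f(\mv{v})=1$. For a probe $\omega=(e,\xi)$ at $w$,
\[
F_{S,\omega}(\mv{v})=\xi\bigl(\ell(u(e))\bigr)\,1(\ell(w)\in S).
\]
Every receiver is a sum of such forms with the same $w$ and pairwise disjoint sets $S$. At most one of its terms is therefore nonzero, and that term lies in $\mathcal{Z}$.

\section{Proof of Lemma \ref{lem:spread}}\label{app:spread}

Label each $w$ by a maximizer of $p_w(\cdot)$. Label each $u$ at random, choosing $i$ with probability at least $|v_{u,i}|^2$. This is possible by Lemma \ref{lem:size}(b). The expected fraction of satisfied edges in $\cE_w$ is then at least $\max_ap_w(a)$. The expected fraction of satisfied edges in $\cE$ is at most $\val$, which proves the lemma.

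\section{Proof of Lemma \ref{lem:mgf}}\label{app:mgf}

Write $p_w(S)=\sum_{a\in S}p_w(a)$ and $\beta=1+10\eta$. We first find a balanced partition.

For a uniform seed $b$, the cells of distinct labels are pairwise independent, because $q$ is a prime larger than $n$. A label falls in a given cell $S$ with probability within $1/q$ of $1/B$, and $1/q\le\eta/B$ for large $n$. Thus $p_w(S)$ has mean at least $(1-\eta)p_w/B$, and variance at most
\[
\frac2B\sum_ap_w(a)^2\le\frac{2p_w}{BL^4}.
\]
By Chebyshev's inequality and a union bound, the probability that some cell has $p_w(S)<(1-2\eta)p_w/B$ is at most
\[
\frac{2B^2}{\eta^2L^4p_w}\le\frac{256}{\eta^4L}.
\]
Here we used $p_w\ge1/(2L)$ and $B=8L/\eta$. The bound is below $1$ for large $n$. Since $(1-2\eta)(1+13\eta)\ge\beta$, there is a seed $b$ for which every cell satisfies
\[
p_w(S)\ge\frac{\kappa\beta}{2LB}.
\]

Fix this seed. For $\omega$ uniform on $\Omega_w$, we have $\E|F_{S,\omega}(\mv{v})|^2=p_w(S)$. The law of $F_{S,\omega}(\mv{v})$ is invariant under multiplication by elements of $\mathcal{Z}$. Hence its real part is symmetric and has variance $p_w(S)/\kappa\ge\beta/(2LB)$.

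For any symmetric variable $V$, we have $\E e^{sV}=\E\cosh(sV)\ge1+s^2\E V^2/2$. The $M$ terms in (\ref{eq:X}) are independent, so
\[
\E\,e^{sY_j}\ge(1+x)^M,\qquad x=\frac{\beta s^2}{4LB}.
\]
If $0\le s\le4L$, then $x\le4\beta L/B=\beta\eta/2\le\eta$, and so $\ln(1+x)\ge(1-\eta)x$. Summing over $j$ and using $JM=B$ gives (\ref{eq:mgf}).

\section{Proof of Lemma \ref{lem:budget}}\label{app:budget}

Take a feasible allocation, and choose the seed $c$ uniformly at random. The list entries $z_1,\ldots,z_q$ are pairwise independent. Each of them equals any given element of $\Omega_w^M$ with probability at least $1/(2|\Omega_w|^M)$, because $q\ge|\Omega_w|^M$.

For each $j$ with $y_j>0$, put $k_j=\lceil2e^{\gamma_j}/\eta\rceil$. Then
\[
k_j\le3e^{\gamma_j}/\eta\le3D/\eta\le q .
\]
Call $t\in[k_j]$ a {\it hit} for $j$ if $Y_j(z_t)\ge y_j$. The number of hits has mean at least $k_je^{-\gamma_j}/2\ge1/\eta$. By pairwise independence, its variance is at most its mean. Chebyshev's inequality shows that $j$ has a hit with probability at least $1-\eta$.

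Let $\mathcal{J}$ be the set of sub-channels that have a hit, and let $t_j$ be the first hit for $j\in\mathcal{J}$. By (\ref{eq:slack}),
\[
\sum_{j\in\mathcal{J}}\ln t_j\le\sum_{j=1}^J\gamma_j+J\ln(3/\eta)\le L .
\]
So these choices define a Type II receiver, unless $\mathcal{J}$ is empty. In either case, the feasibility of $\mv{v}$ gives
\[
\sum_{j\in\mathcal{J}}y_j\le\mathrm{Re}\sum_{j\in\mathcal{J}}X_{j,z_{t_j}}(\mv{v})\le1 .
\]
Taking the expectation over $c$ yields $(1-\eta)\sum_jy_j\le1$.

\section{Proof of Lemma \ref{lem:dual}}\label{app:dual}

Suppose that the conclusion fails. Fix the seed $b$ provided by Lemma \ref{lem:mgf}, and again write $\beta=1+10\eta$.

{\it Step 1: the subproblems.} We have $\phi_j(\theta)\ge0$, and for all $y>0$,
\[
\Pr(Y_j\ge y)\le e^{\phi_j(\theta)-\theta y}.
\]
For a value $y$ taken by $Y_j$, this follows from (\ref{eq:phi}). For any other $y$, pass to the next larger value of $Y_j$; if there is none, the probability is zero. Hence, for $\theta>0$,
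\[
\E\,e^{(1-\eta)\theta Y_j}\le1+\int_0^\infty(1-\eta)\theta\,e^{(1-\eta)\theta y}\,e^{\phi_j(\theta)-\theta y}\,dy\le\frac{e^{\phi_j(\theta)}}{\eta}.
\]
The resulting bound also holds for $\theta=0$. Combining it with (\ref{eq:mgf}) at $s=(1-\eta)\theta$ gives
\begin{equation}\label{eq:sumphi}
\sum_{j=1}^J\phi_j(\theta)\ge(1-\eta)^3\beta\,\frac{\theta^2}{4L}-J\ln\frac1\eta,\qquad0\le\theta\le4L .
\end{equation}

{\it Step 2: the price.} Call an allocation {\it $\theta$-optimal} if each of its options attains the maximum in (\ref{eq:phi}). Let $\theta$ be the largest price in $[0,4L]$ for which some $\theta$-optimal allocation is feasible for {\bf P4}. Such a price exists: the zero allocation is $0$-optimal, and each of the finitely many allocations is optimal on a closed set of prices.

Suppose that $\theta<4L$. Some fixed allocation is optimal along a sequence of prices decreasing strictly to $\theta$. This allocation is $\theta$-optimal, and it is infeasible by the choice of $\theta$. Move from the feasible $\theta$-optimal allocation to this one, changing one sub-channel at a time. Every intermediate allocation is $\theta$-optimal, and each step changes the total cost by at most $J$. Just before the budget is first exceeded, the total cost is therefore above $(1-\eta)L-J$.

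We have thus found a feasible $\theta$-optimal allocation whose total cost $C$ satisfies
\[
\theta=4L\qquad\text{or}\qquad C>(1-\eta)L-J .
\]

{\it Step 3: the contradiction.} For this allocation, Lemma \ref{lem:budget} and (\ref{eq:sumphi}) give
\begin{equation}\label{eq:final}
\frac{\theta}{1-\eta}\ge\theta\sum_jy_j=C+\sum_j\phi_j(\theta)\ge C+(1-\eta)^3\beta\,\frac{\theta^2}{4L}-J\ln\frac1\eta .
\end{equation}

First let $\theta=4L$. By (\ref{eq:slack}) and $C\ge0$, inequality (\ref{eq:final}) implies $(1-\eta)^4\beta\le1+\eta/4$. This is false, since $(1-4\eta)(1+10\eta)>1+5\eta$.

Now let $C>(1-\eta)L-J$. By (\ref{eq:slack}), we have $C-J\ln(1/\eta)\ge(1-2\eta)L$. Then (\ref{eq:final}) forces $\theta>0$, and the inequality of arithmetic and geometric means gives
\[
\frac{\theta}{1-\eta}\ge(1-2\eta)L+(1-\eta)^3\beta\,\frac{\theta^2}{4L}\ge\theta\sqrt{(1-2\eta)(1-\eta)^3\beta}.
\]
Thus $(1-2\eta)(1-\eta)^5\beta\le1$. This is also false, since $(1-7\eta)(1+10\eta)>1$.

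\section{Proof of Lemma \ref{lem:sdr}}\label{app:sdr}

Let $R^\star$ be the value of the relaxed problem. We may assume $R^\star>0$. Let $\chi$ be the sum of the squared moduli of $d$ independent standard Gaussian variables over $\mathbb{F}$. For $s=(1-\eta)\kappa/2$, we have $\E e^{s\chi}=\eta^{-\kappa d/2}$.

Consider $\mv{S}$ before scaling, and let $Z$ be one of the $K+1$ quantities $\Tr(\mv{S})/P_t$ and $\Tr(\mv{G}_k\mv{S}\mv{G}_k^{\dag})/\Gamma_k$. By diagonalization, $Z$ is a combination of independent copies of $\chi$, with nonnegative weights whose sum is at most $1$. Convexity gives $\E e^{sZ}\le\eta^{-\kappa d/2}$. With $t=(1+\eta)(\ln K)/s$, we obtain
\[
\Pr(Z>t)\le\eta^{-\kappa d/2}K^{-1-\eta}.
\]
So $\mv{S}/t$ is feasible with probability $1-o(1)$ as $K\to\infty$.

The objective $Z_0=\Tr(\mv{H}\mv{S}\mv{H}^{\dag})$ is a positive semidefinite quadratic form in Gaussian variables. It satisfies $\E Z_0=dR^\star$ and $\E Z_0^2\le3(\E Z_0)^2$. By the Paley--Zygmund inequality, $Z_0\ge(1-\eta)dR^\star$ with probability at least $\eta^2/3$.

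For large $K$, one trial therefore produces a feasible matrix of value at least $(1-\eta)dR^\star/t$ with probability at least $\eta^2/4$. Take $\eta$ small compared with $\epsilon$, and use $O(\eta^{-2})$ trials.

\section{Proof of Lemma \ref{lem:cube}}\label{app:cube}

Let $\mv{y}\in[-1,1]^K$ and $r=\|\mv{\Pi}\mv{y}\|$. The vector $\mv{v}=\mv{G}^+\mv{y}$ satisfies $\|\mv{G}\mv{v}\|_\infty=\|\mv{y}-\mv{\Pi}\mv{y}\|_\infty\le1+r$. By homogeneity, and since $f^\star\le1$,
\[
f(\mv{v})\le f^\star(1+r)^2\le(1+\eta)f^\star+(1+1/\eta)r^2 .
\]
Hence $\Phi\le(1+\eta)f^\star$ on $[-1,1]^K$. If $\val=1$, then Lemma \ref{lem:size}(c) provides $\mv{y}=\mv{G}\mv{v}\in\{0,\pm1\}^K$ with $\Phi(\mv{y})=1$.

Write $\Phi(\mv{y})=\mv{y}^T\mv{A}_0\mv{y}$. The symmetric matrix $\mv{A}_0$ is rational and computable in polynomial time. Evaluating $\Phi$ at the coordinate vectors shows that the diagonal entries of $\mv{A}_0$ lie in $[-1-1/\eta,\,1+\eta]$.

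Let $\tau=2K\lceil\ln K\rceil^2$, and substitute
\[
y_k=\frac1\tau\sum_{l=1}^\tau x_{k,l},\qquad x_{k,l}\in\{-1,1\}.
\]
This gives a quadratic form in $N=K\tau$ signs. Let $\mv{A}$ be its matrix with the diagonal set to zero. Then
\[
\mv{x}^T\mv{A}\mv{x}=\Phi(\mv{y})-\frac{\Tr(\mv{A}_0)}{\tau},\qquad\frac{|\Tr(\mv{A}_0)|}{\tau}\le\frac{1+1/\eta}{2(\ln K)^2}.
\]
Every $\mv{x}$ gives a point $\mv{y}\in[-1,1]^K$. Since $\tau$ is even, every point of $\{0,\pm1\}^K$ arises in this way. Both assertions follow.

\section{Proof of Lemma \ref{lem:round}}\label{app:round}

We may assume $R^\star>0$. By the definition of $R^\star$, every random vector $\mv{a}$ with finite second moments satisfies
\begin{equation}\label{eq:up}
\E[\mv{a}^T\mv{A}\mv{a}]\le R^\star\max_i\E a_i^2 .
\end{equation}
Suppose in addition that $\mv{a}$ always has at most $m$ nonzero coordinates. Then $m\,\mathrm{diag}(a_i^2)-\mv{a}\mv{a}^T\succeq0$ by the Cauchy--Schwarz inequality. Take the expectation of this matrix and pair it with $\mv{A}$. Since $\mv{A}$ has zero diagonal, we get
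\begin{equation}\label{eq:down}
-\E[\mv{a}^T\mv{A}\mv{a}]\le mR^\star\max_i\E a_i^2 .
\end{equation}

Let $\mv{r}=\mv{h}-\mv{y}$ be the truncated part. From $\Pr(|h_i|>t)\le e^{-t^2/2}$ we obtain, for large $N$,
\[
\Pr(r_i\ne0)\le N^{-(1+\eta)/2},\qquad\E r_i^2\le(T^2+2)e^{-T^2/2}\le N^{-1/2-\eta/3}.
\]
Let $\mathcal{A}$ be the event that $\mv{r}$ has at most $\sqrt N$ nonzero coordinates. Markov's inequality gives $\Pr(\mathcal{A}^c)\le N^{-\eta/2}$.

Put $\mu=N^{-\eta/12}$ and $\mv{a}=\mu\mv{h}+\mv{r}/\mu$. Expanding both sides verifies the identity
\begin{equation}\label{eq:id}
\mv{y}^T\mv{A}\mv{y}=(1+\mu^2)\,\mv{h}^T\mv{A}\mv{h}+(1+\mu^{-2})\,\mv{r}^T\mv{A}\mv{r}-\mv{a}^T\mv{A}\mv{a}.
\end{equation}
We multiply (\ref{eq:id}) by $1(\mathcal{A})$ and bound the expectations of its three terms.
\begin{itemize}
\item By the Cauchy--Schwarz inequality, $\E[h_i^2\,1(\mathcal{A}^c)]\le\sqrt3\,N^{-\eta/4}$. Since $\E[\mv{h}^T\mv{A}\mv{h}]=R^\star$, applying (\ref{eq:up}) to $1(\mathcal{A}^c)\mv{h}$ gives
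\[
\E[1(\mathcal{A})\,\mv{h}^T\mv{A}\mv{h}]\ge(1-\sqrt3\,N^{-\eta/4})R^\star .
\]
\item Applying (\ref{eq:down}) to $1(\mathcal{A})\mv{r}$ with $m=\sqrt N$ gives
\[
(1+\mu^{-2})\,\E[1(\mathcal{A})\,\mv{r}^T\mv{A}\mv{r}]\ge-2N^{-\eta/6}R^\star .
\]
\item We have $\E a_i^2\le2\mu^2+2\mu^{-2}\E r_i^2\le4N^{-\eta/6}$. Applying (\ref{eq:up}) to $1(\mathcal{A})\mv{a}$ gives
\[
\E[1(\mathcal{A})\,\mv{a}^T\mv{A}\mv{a}]\le4N^{-\eta/6}R^\star .
\]
\end{itemize}
Hence $\E[1(\mathcal{A})\,\mv{y}^T\mv{A}\mv{y}]\ge(1-\eta)R^\star$ for large $N$.

The value $Z$ produced by one trial lies in $[0,R^\star]$ and is at least $1(\mathcal{A})\,\mv{y}^T\mv{A}\mv{y}/T^2$. So $\E Z\ge(1-\eta)R^\star/T^2$. As $Z\le R^\star$, it follows that
\[
\Pr\bigl(Z\ge(1-2\eta)R^\star/T^2\bigr)\ge\eta/T^2 .
\]
Thus $\lceil2T^2/\eta\rceil$ independent trials succeed with probability at least $2/3$.

\end{document}
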